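\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\R}{\mathbf{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\title{Regularity of limits of metrics with Ricci curvature bounded in $W^{-1,p}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the codimension four theorem for non-collapsed Riemannian $n$-manifolds whose Ricci curvature is bounded only in $W^{-1,p}$ with $p>n$, using the heat equation in place of comparison geometry.
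\end{abstract}

\maketitle

\section{Introduction}
Fix $n\geq4$, $n<p<\infty$ and $K,v>0$. Let $\cM$ be the class of closed connected Riemannian $n$-manifolds $(M,g)$ such that
\begin{equation}\label{eq:ric}
R_{ij}=\nabla_kS^k_{ij}+E_{ij},\qquad \|S\|_{L^p}+\|E\|_{L^{p/2}}^{1/2}\leq K
\end{equation}
for some smooth tensors $S,E$ symmetric in $i,j$, and such that $\mathrm{Vol}\,B(x,r)\geq vr^n$ for all $x$ and all $r\leq1$. The harmonic radius $r_h(x)$ is the supremum of those $r$ for which $B(x,r)$ has harmonic coordinates with $\frac12\delta_{ij}\leq g_{ij}\leq2\delta_{ij}$ and $r^{1-n/p}\|\partial g\|_{L^p}\leq1$.

\begin{theorem}\label{thm:main}
For every $\eta\in(0,1)$ there is $C=C(n,p,K,v,\eta)$ such that
\begin{equation}\label{eq:main}
\mathrm{Vol}\{y\in B(x,1):r_h(y)\leq r\}\leq Cr^{4-\eta}
\end{equation}
for all $(M,g)\in\cM$, $x\in M$ and $r>0$. Every pointed sequence in $\cM$ has a subsequence with a Gromov-Hausdorff limit. Outside a closed set of local Minkowski dimension at most $n-4$, the limit is a manifold with a $W^{1,p}$ metric and the convergence is in $C^\alpha$ for all $\alpha<1-n/p$.

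If moreover $\Ric(g_i)=\lambda g_i+\dv S_i+E_i$ with $S_i\to0$ in $L^p$ and $E_i\to0$ in $L^{p/2}$, then the limit is a smooth Einstein manifold outside this set.
\end{theorem}

\begin{theorem}\label{thm:four}
If $n=4$, then for each $V$ the oriented manifolds in $\cM$ with volume at most $V$ have only finitely many diffeomorphism types.
\end{theorem}

For example, \eqref{eq:ric} holds if $g$ admits a metric connection whose torsion is bounded in $L^p$ and whose Ricci tensor is bounded in $L^{p/2}$. Indeed, the Ricci tensors of $\nabla$ and $\nabla+A$ differ by contractions of $\nabla A$ and $A\otimes A$, and $A$ is controlled by the torsion. No derivative of the torsion and no restriction on the holonomy is needed. The condition also holds if $\Ric+\mathcal L_Xg$ is bounded in $L^{p/2}$ for some vector field $X$ bounded in $L^p$.

Our motivation comes from the equation $(\omega+\ddbar\varphi)^m=e^f\omega^m$. Yau's Laplacian estimate uses two derivatives of $f$, and this is the obstacle that Sz\'ekelyhidi and Tosatti~\cite{ST} avoid, by means of a parabolic flow, when they prove that weak K\"ahler-Einstein metrics are smooth. On a fixed K\"ahler manifold a $W^{1,p}$ bound on $f$ with $p>2m$ is enough (Chen-He~\cite{CH}), and so is a H\"older bound (Li-Wang-Zheng~\cite{LWZ}). When the background degenerates one relies instead on the theory of Cheeger-Colding~\cite{CC} and Cheeger-Naber~\cite{CN}. That theory assumes bounded Ricci curvature, which again means two derivatives of the volume form. Theorem~\ref{thm:main} removes one of them. If a K\"ahler metric of bounded volume satisfies $\Ric(\omega)=\lambda\omega+\ddbar h$, then \eqref{eq:ric} holds with $|S|\leq C|\nabla h|$. For instance, the theorem applies to the time slices of the K\"ahler-Ricci flow on a Fano manifold, using only Perelman's gradient and volume bounds~\cite{SeT}. For that flow more is known, by the work of Tian-Zhang~\cite{TZ}, Chen-Wang~\cite{CW} and Bamler~\cite{Bam}.

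For bounded Ricci curvature both theorems are due to Cheeger-Naber~\cite{CN}. Zhang-Zhu~\cite{ZZ} extended the codimension four theorem to the case where $\Ric+\nabla^2h$ and $\nabla h$ are bounded, and this is the closest result to ours that we know of. For integral and Kato bounds on the Ricci curvature see Petersen-Wei~\cite{PW}, \cite{TZ} and Carron-Mondello-Tewodrose~\cite{CMT}. Scalar distributional lower bounds are studied by Sturm~\cite{St}. We do not treat the scale invariant case $p=n$, nor the case $\eta=0$, which Jiang-Naber~\cite{JN} proved for bounded Ricci curvature.

The main problem is that \eqref{eq:ric} gives no control of the negative part of the Ricci tensor in any Lebesgue or Kato norm, and a general $S$ cannot be absorbed into a drift. So there is no Laplacian comparison theorem, and at the outset there is no Sobolev inequality.

To deal with this we begin with the Fisher information of the heat kernel, as in Nash~\cite{Nash} and Ni~\cite{Ni}. In its evolution the Ricci tensor appears under an integral sign, and after an integration by parts the Hessian term absorbs all the errors. The resulting bound controls the heat semigroup on divergences, so every later use of the Bochner formula can be handled by Duhamel's principle. As in \cite{CMT}, limits of rescalings are then $\mathrm{RCD}(0,n)$ spaces. Singularities of codimension two are excluded by the slicing strategy of \cite{CN}. The transformation theorem which this needs is deduced from a Liouville property, in the spirit of \cite{CJN}.

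In Section~\ref{sec:heat} we prove the heat kernel estimates, and in Section~\ref{sec:limits} we use them to study limits of rescaled metrics. The two theorems are proved in Sections~\ref{sec:main} and~\ref{sec:four}.

\section{Estimates for the heat equation}\label{sec:heat}
Let $(M,g)\in\cM$. We write $P_t=e^{t\Delta}$, $h_t(x,y)$ for its kernel, and $|U|$ for the volume of a set $U$. We put
\[ b=|S|+|E|^{1/2},\qquad \gamma=\tfrac12(1-n/p), \]
so that $\|b\|_p\leq K$. The Nash entropy is
\[ \cN_x(t)=-\int h_t(x,\cdot)\log h_t(x,\cdot)-\frac n2\log(4\pi et). \]
On a closed manifold it tends to zero uniformly as $t\to0$ (see \cite{Ni}), and we set $\cN_x(0)=0$.

\begin{proposition}\label{prop:heat}
There are $T,C>0$ depending only on $n,p,K,v$ such that for $t\leq T$ and $r^2\leq T$ we have
\begin{gather}
\|\nabla P_t\phi\|_q\leq Ct^{-1/2}\|\phi\|_q\quad(q=1,\infty),\qquad \|\Delta P_t\phi\|_\infty\leq Ct^{-1}\|\phi\|_\infty,\label{eq:grad}\\
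|\nabla P_t\phi|^2+\frac{2t}n(\Delta P_t\phi)^2\leq P_t|\nabla\phi|^2+Ct^{\gamma/2}\|\nabla\phi\|_\infty^2,\label{eq:BL}\\
\inf_{a\in\R}\int_{B(x,r)}|\phi-a|\leq Cr\int_{B(x,Cr)}|\nabla\phi|,\label{eq:PI}\\
h_t(x,y)\leq Ct^{-n/2}e^{-d(x,y)^2/Ct},\qquad |B(x,r)|\leq Cr^n,\label{eq:gauss}\\
\cN_x(t)\leq\cN_x(s)+Ct^\gamma\quad\text{for }0\leq s\leq t.\label{eq:mono}
\end{gather}
\end{proposition}

The proof is a continuity argument in the time scale. Let $\Lambda\geq1$ be a constant to be chosen at the end, and put $\kappa(t)=\Lambda^{1/p}Kt^\gamma$. Choose $T\leq1$ with $\kappa(T)\leq\kappa_0$, where $\kappa_0=\kappa_0(n,p)$ is small. Let $\tau\leq T$ be maximal such that $h_t\leq\Lambda t^{-n/2}$ for all $t\leq\tau$. The small time asymptotics of the heat kernel show that $\tau>0$. By H\"older's inequality,
\begin{equation}\label{eq:b}
(P_tb^q)^{1/q}\leq\kappa(t)t^{-1/2}\qquad\text{for }1\leq q\leq p,\ t\leq\tau .
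\end{equation}
In the four lemmas below $t\leq\tau$, and the constants do not depend on $\Lambda$, $K$ or $v$.

\begin{lemma}\label{lem:fisher}
The Fisher information $I(t)=\int|\nabla h_t(x,\cdot)|^2/h_t(x,\cdot)$ satisfies $tI(t)\leq\frac n2+C\kappa(t)$.
\end{lemma}
\begin{proof}
Write $h_t(x,\cdot)=u=e^{-f}$ and $J=\int|\nabla^2f|^2u$. The Bochner formula gives
\[ I'=-2J-2\int\Ric(\nabla f,\nabla f)u. \]
Since $I=\int(\Delta f)u$, we have $I^2\leq nJ$. Also
\[ \int|\nabla f|^4u=\int\dv(|\nabla f|^2\nabla f)\,u\leq(2+\sqrt n)\int|\nabla f|^2|\nabla^2f|u, \]
so $\int|\nabla f|^4u\leq CJ$. We now insert \eqref{eq:ric}, integrate by parts, and use \eqref{eq:b} with $q=4$:
\[ \begin{aligned}
\left|\int\Ric(\nabla f,\nabla f)u\right|&\leq\int\left(2b|\nabla f||\nabla^2f|+b|\nabla f|^3+b^2|\nabla f|^2\right)u\\
&\leq C\left(\kappa t^{-1/2}J^{3/4}+\kappa^2t^{-1}J^{1/2}\right)\leq C\kappa\,(J+t^{-2}).
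\end{aligned} \]
Fix $t_1\leq\tau$ and put $\kappa_1=\kappa(t_1)$. On $(0,t_1]$ the function $y=tI$ satisfies
\[ ty'\leq y-\tfrac2n(1-C\kappa_1)y^2+C\kappa_1. \]
The positive root of the right hand side is at most $\frac n2+C\kappa_1$. If $y(t_1)$ exceeded this root, then $y$ would blow up backwards at a finite value of $\log t$, which is impossible.
\end{proof}

By the Cauchy-Schwarz inequality the lemma implies, for any vector field $V$,
\begin{equation}\label{eq:div}
|P_t\dv V|\leq Ct^{-1/2}(P_t|V|^2)^{1/2},\qquad \|\nabla P_t\phi\|_1\leq Ct^{-1/2}\|\phi\|_1 .
\end{equation}
The time derivative of $\int d(x,\cdot)h_t(x,\cdot)$ is at most $\sqrt I$, so
\begin{equation}\label{eq:moment}
\int d(x,y)h_t(x,y)\,dy\leq C\sqrt t .
\end{equation}
From \eqref{eq:b} and \eqref{eq:div} we also get the following bound for the errors in Duhamel's formula. If $|V_s|\leq Ab$ and $|e_s|\leq A(b^2+bs^{-1/2})$ for a constant $A$, then
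\begin{equation}\label{eq:duhamel}
\left|\int_0^tP_{t-s}(\dv V_s+e_s)\,ds\right|\leq CA\int_0^t\left(\frac{\kappa(t-s)}{t-s}+\frac{\kappa(t-s)}{\sqrt{s(t-s)}}\right)ds\leq CA\kappa(t).
\end{equation}

\begin{lemma}\label{lem:grad}
The estimates \eqref{eq:grad} hold, and so does \eqref{eq:BL} with $\kappa(t)^{1/2}$ in place of $t^{\gamma/2}$.
\end{lemma}
\begin{proof}
We may assume that $\phi$ is smooth. Let $w=P_t\phi$ and $V^k=S^k_{ij}\nabla^iw\nabla^jw$. For $0<\delta<1$ the Bochner formula and \eqref{eq:ric} give
\begin{equation}\label{eq:bochner}
\left(\frac\partial{\partial t}-\Delta\right)|\nabla w|^2\leq-2(1-\delta)|\nabla^2w|^2-2\dv V+C\delta^{-1}b^2|\nabla w|^2 .
\end{equation}
Take $\delta=\frac12$. The function $Z=t|\nabla w|^2+w^2$ satisfies $(\partial_t-\Delta)Z\leq-2\dv(tV)+Cb^2Z$, and $|tV|\leq bZ$. By \eqref{eq:duhamel},
\[ \sup_{M\times[0,\tau]}Z\leq\|\phi\|_\infty^2+C\kappa_0\sup_{M\times[0,\tau]}Z . \]
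For small $\kappa_0$ this bounds $\|\nabla P_t\phi\|_\infty$. The rest of \eqref{eq:grad} follows from \eqref{eq:div}, since $\Delta P_t=P_{t/2}\dv\nabla P_{t/2}$.

The same argument applied to $|\nabla w|^2$ gives $|\nabla w|^2\leq2\|\nabla\phi\|_\infty^2$. We now apply Duhamel's formula to \eqref{eq:bochner} and keep the Hessian term. Since $nP_{t-s}|\nabla^2w(s)|^2\geq(\Delta w(t))^2$, we get
\[ |\nabla w|^2+(1-\delta)\frac{2t}n(\Delta w)^2\leq P_t|\nabla\phi|^2+C\delta^{-1}\kappa(t)\|\nabla\phi\|_\infty^2 . \]
By \eqref{eq:div} we have $t(\Delta w)^2\leq C\|\nabla\phi\|_\infty^2$, so it remains to take $\delta=\kappa(t)^{1/2}$.
\end{proof}

The next lemma is a weak form of Hamilton's gradient estimate~\cite{Ham}. We will use it for two pairs $(\epsilon,A)$, both determined by $n$ and $p$.

\begin{lemma}\label{lem:harnack}
Given $\epsilon\in(0,1)$ and $A>0$ there is $c>0$ such that the following holds if $\kappa_0$ is small in terms of $\epsilon,A,n,p$. If $0\leq\phi\leq1$ and $P_t\phi(x)\geq\epsilon$, then $P_t\phi\geq c$ on $B(x,A\sqrt t)$.
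\end{lemma}
\begin{proof}
Define $c$ by $\sqrt{\log(e/c)}=\sqrt{\log(2e/\epsilon)}+A/2$. Let $w=P_t\phi+c$ and $f=\log w$, so that $c\leq w\leq2$. By Lemma~\ref{lem:grad} we have $t|\nabla f|^2\leq C(c)$. The function $Z=tw|\nabla f|^2+w\log(w/2)$ satisfies
\[ \left(\frac\partial{\partial t}-\Delta\right)Z=-2tw\left(|\nabla^2f|^2+\Ric(\nabla f,\nabla f)\right)\leq\dv V+C(c)(b^2+bt^{-1/2}), \]
where $V^k=-2twS^k_{ij}\nabla^if\nabla^jf$, and so $|V|\leq C(c)b$. For smooth $\phi$ we have $Z\leq0$ at $t=0$, and \eqref{eq:duhamel} gives $Z\leq C(c)\kappa_0\leq w$. By approximation this holds for all $\phi$. It says that $t|\nabla f|^2\leq\log(2e/w)$, so the gradient of $\sqrt{\log(2e/w)}$ is at most $1/(2\sqrt t)$. Hence $w\geq2c$ on $B(x,A\sqrt t)$.
\end{proof}

\begin{lemma}\label{lem:PI}
There is $c>0$ such that for $r\leq c\sqrt\tau$ we have $|B(x,2r)|\leq C|B(x,r)|$, and \eqref{eq:PI} holds.
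\end{lemma}
\begin{proof}
By \eqref{eq:moment} there is $A_0\geq1$ such that $h_t(x,\cdot)$ has mass at least $\frac12$ in $B(x,A_0\sqrt t)$. Put $r=A_0\sqrt t$. Lemma~\ref{lem:harnack} gives $P_t1_{B(x,r)}\geq c$ on $B(x,2r)$, and integrating this proves the doubling property.

For \eqref{eq:PI} we localize an argument of Ledoux~\cite{Led}. Let $B=B(x,r)$ and $t=r^2$. By doubling, fix $\epsilon=\epsilon(n,p)$ such that $0<\epsilon\leq|B|/(2|3B|)$ for all such balls. Let $U$ be an open set with smooth boundary, and suppose first that both $U\cap B$ and $B\setminus U$ have volume at least $\epsilon|B|$. By symmetry of the heat kernel,
\[ \int_{(A_0+1)B}P_t1_U\geq\tfrac12\epsilon|B|. \]
Doubling and Lemma~\ref{lem:harnack} then give $P_t1_U\geq c$ on $B$. The same holds for the complement of $U$. So $\phi=1_B\,\mathrm{sign}(1_U-P_t1_U)$ satisfies
\[ c|B|\leq\int_U(\phi-P_t\phi). \]
For $A\geq2$ let $\chi$ be a cutoff function equal to $1$ on $AB$ and supported in $2AB$, with $|\nabla\chi|\leq2/(Ar)$. By \eqref{eq:moment} we have $\int(1-\chi)|P_t\phi|\leq C|B|/A$. By the divergence theorem and \eqref{eq:grad},
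\[ \int_U\chi(\phi-P_t\phi)=-\int_0^t\!\!\int_U\chi\,\Delta P_s\phi\,ds\leq Cr\,\mathrm{Area}(\partial U\cap2AB)+C|B|/A. \]
Fixing $A$ large, we obtain
\begin{equation}\label{eq:iso}
|B|\leq Cr\,\mathrm{Area}(\partial U\cap2AB).
\end{equation}

Now suppose only that $|U\cap B|\leq\frac12|B|$. For $y\in U\cap B$, the proportion of $B(y,\rho)$ lying outside $U$ is continuous in $\rho$. It is zero for small $\rho$, and at least $\epsilon$ for $\rho=2r$. Choose $\rho_y\leq2r$ where it equals $\epsilon$, so that \eqref{eq:iso} applies to $B(y,\rho_y)$. The Vitali lemma for the balls $B(y,2A\rho_y)$, together with doubling, gives
\[ |U\cap B|\leq Cr\,\mathrm{Area}(\partial U\cap5AB). \]
Then \eqref{eq:PI} follows from the coarea formula, with $a$ a median of $\phi$ on $B$.
\end{proof}

We can now close the continuity argument. Doubling and \eqref{eq:PI} imply the $L^2$ Poincar\'e inequality~\cite{HK}. By Saloff-Coste~\cite{SC} they therefore imply
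\begin{equation}\label{eq:SC}
h_t(x,y)\leq C|B(x,\sqrt t)|^{-1}e^{-d(x,y)^2/Ct}\qquad\text{for }t\leq c\tau,
\end{equation}
with $c,C$ depending only on $n,p$. Since $\sup h_t$ is non-increasing in $t$, we get $h_t\leq C_1v^{-1}t^{-n/2}$ for all $t\leq2\tau$, where $C_1=C_1(n,p)$. If we choose $\Lambda=\max(1,C_1/v)$, it follows that $\tau=T$.

Next, $\cN_x'=I-n/(2t)$, so Lemma~\ref{lem:fisher} gives \eqref{eq:mono}. In particular $\cN_x(t)\leq C$. On the other hand \eqref{eq:SC} shows that $\cN_x(t)\geq\log(t^{-n/2}|B(x,\sqrt t)|)-C$, and the volume bound in \eqref{eq:gauss} follows. After decreasing $T$, this proves Proposition~\ref{prop:heat}.

\section{Limits of rescaled metrics}\label{sec:limits}
From now on our manifolds are oriented. We remove this assumption from Theorem~\ref{thm:main} at the end of Section~\ref{sec:main}.

By the two-sided volume bounds, every pointed sequence in $\cM$ subconverges in the measured Gromov-Hausdorff sense to a proper length space $(X,d,m,x)$. The same is true of a \emph{blow-up sequence} $(M_i,g_i,x_i)$, by which we mean that $(M_i,r_i^2g_i)\in\cM$ for some $r_i\to0$. We then call $X$ a \emph{blow-up limit}. Along a blow-up sequence $\|b\|_p\to0$, and Proposition~\ref{prop:heat} holds up to time $T/r_i^2$, with the errors in \eqref{eq:BL} and \eqref{eq:mono} tending to zero for each fixed $t$. By a diagonal argument, tangent cones of either kind of limit are blow-up limits, and so are tangent cones at infinity of blow-up limits. We write $B_R=B(x_i,R)$, and we pass to subsequences freely.

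Since $r_h$ is $1$-Lipschitz, we may assume that it converges to a function $\bar r:X\to[0,\infty]$. Let $\Sigma=\{\bar r=0\}$, and call the other points \emph{regular}. By the standard theory of harmonic coordinates~\cite{AC92}, $X\setminus\Sigma$ is a manifold on which the metrics converge in $C^\alpha$ and weakly in $W^{1,p}$. In harmonic coordinates \eqref{eq:ric} reads
\begin{equation}\label{eq:harm}
\partial_k(g^{kl}\partial_lg_{ij})=-2\partial_kS^k_{ij}-2E_{ij}+\partial g*\partial g+\partial g*S .
\end{equation}
Since $p>n$, the space $L^{p/2}$ embeds compactly in $W^{-1,p}$ on bounded domains. So if $S\to0$ in $L^p$, the $L^p$ estimates for equations in divergence form show that the metrics converge strongly in $W^{1,p}_{loc}$. We can then pass to the limit in \eqref{eq:harm}. In particular, the regular part of a blow-up limit is smooth and Ricci-flat. If moreover $X=\R^n$ and $\Sigma=\emptyset$, then solving Dirichlet problems on large balls shows that $\bar r=\infty$, as in \cite{AC92}.

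\begin{proposition}\label{prop:limits}
A blow-up limit $X$ is an $\mathrm{RCD}(0,n)$ space, and $m$ is a multiple of the Hausdorff measure $\mathcal H^n$. A point of $X$ is regular if and only if one of its tangent cones is $\R^n$.
\end{proposition}

We first record two tools, valid along a blow-up sequence for bounded radii $r$. The first is that each ball $B(x,r)$ has a cutoff function $\chi$, equal to $1$ on it and supported in $B(x,2r)$, with
\begin{equation}\label{eq:cutoff}
r|\nabla\chi|+r^2|\Delta\chi|\leq C.
\end{equation}
Indeed, by \eqref{eq:moment}, for a small fixed $c$ the function $P_{cr^2}1_{B(x,3r/2)}$ is at least $\frac34$ on $B(x,r)$ and at most $\frac14$ outside $B(x,2r)$. We compose it with a fixed smooth function and use \eqref{eq:grad}.

The second is that a harmonic function $u$ on $B(x,2r)$ satisfies
\begin{equation}\label{eq:harmonic}
\sup_{B(x,r)}|\nabla u|^2+r^2\fint_{B(x,r)}|\nabla^2u|^2\leq C\fint_{B(x,2r)}|\nabla u|^2 .
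\end{equation}
To see this, note that \eqref{eq:gauss} gives a uniform local Sobolev inequality~\cite{Var}. By \eqref{eq:bochner} the function $w=|\nabla u|^2$ satisfies
\begin{equation}\label{eq:bochner2}
\Delta w\geq|\nabla^2u|^2+\dv V-Cb^2w,\qquad|V|\leq2bw .
\end{equation}
As $b\in L^p$ with $p>n$, Moser iteration bounds $w$. Integrating \eqref{eq:bochner2} against a cutoff function then bounds the Hessian.

\begin{lemma}\label{lem:rcd}
Along a blow-up sequence the Dirichlet energies converge in the sense of Mosco to the Cheeger energy of $X$. The heat kernels and the Nash entropies converge locally uniformly. The space $X$ is $\mathrm{RCD}(0,n)$, and $m$ is a multiple of $\mathcal H^n$.
\end{lemma}
\begin{proof}
Embed the $M_i$ and $X$ in a proper metric space in which the convergence takes place. Let $\phi$ be a compactly supported Lipschitz function on this space. Its asymptotic Lipschitz constant $\lip_a\phi$ is upper semicontinuous, so
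\[ \limsup\int_{M_i}|\nabla\phi|^2\leq\int_X(\lip_a\phi)^2\,dm. \]
The Cheeger energy is the $L^2$ relaxation of the right hand side~\cite{AGS}. This proves the upper bound in Mosco convergence.

For the lower bound, let $\phi_i\to\phi$ weakly in $L^2$, with $\int|\nabla\phi_i|^2\to L<\infty$. Fix $t$ and put $G_i=P_t|\nabla P_t\phi_i|^2$. By \eqref{eq:grad} and \eqref{eq:gauss}, the functions $P_t\phi_i$, $P_{2t}\phi_i$ and $G_i$ are uniformly bounded and uniformly Lipschitz. So we may assume that $P_{2t}\phi_i\to\psi_t$ and $G_i\to G$ locally uniformly, and then $\int G\,dm\leq L$. By \eqref{eq:BL} we have $|\nabla P_{2t}\phi_i|^2\leq G_i+o(1)$. Integrating along short geodesics shows that the slope of $\psi_t$ is at most $\sqrt G$, so $\psi_t$ has Cheeger energy at most $L$. The spectral theorem gives $\|\psi_t-\phi\|_2^2\leq2tL$. Letting $t\to0$, we see that $\phi$ has Cheeger energy at most $L$.

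It follows that the Cheeger energy is quadratic, and that the resolvents and the heat semigroups converge strongly~\cite{KS}. By \eqref{eq:grad} and \eqref{eq:gauss} the heat kernels converge locally uniformly, together with their time derivatives. The volume bounds imply $|B_R|\leq Ce^{CR}$ for all $R$, so the Gaussian bound gives the convergence of the entropies.

For $\phi$ as in the first paragraph, \eqref{eq:BL} now passes to the limit:
\[ (\lip P_t\phi)^2+\frac{2t}n(\Delta P_t\phi)^2\leq P_t(\lip_a\phi)^2\qquad\text{on }X. \]
Any $\phi\in W^{1,2}(X)$ is an $L^2$ limit of such functions $\phi_j$ with $\lip_a\phi_j\to|\nabla\phi|$ in $L^2$. As the heat kernel is bounded, the inequality holds for $\phi$ with $P_t|\nabla\phi|^2$ on the right. This is the Bakry-Ledoux inequality $\mathrm{BL}(0,n)$. Letting $t\to0$, it also shows that $\phi$ is $1$-Lipschitz whenever $|\nabla\phi|\leq1$. By \cite[Theorem 7]{EKS} these properties, together with $m(B(x,r))\leq Cr^n$, imply that $X$ is $\mathrm{RCD}(0,n)$. Finally, by \cite{BGHZ}, an $\mathrm{RCD}(0,n)$ space with $m(B(x,r))\leq Cr^n$ for all $x,r$ has $m=c\mathcal H^n$.
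\end{proof}

We can therefore use the results of De Philippis-Gigli~\cite{DPG}. All tangent cones of $X$, including those at infinity, are metric cones. The set of points where no tangent cone splits off $\R^{k+1}$ has Hausdorff dimension at most $k$.

Along a blow-up sequence, consider harmonic maps $u_i:B_{R_i}\to\R^k$ with $R_i\to\infty$ and $u_i(x_i)=0$. We say that they \emph{split} if $\langle\nabla u_i^a,\nabla u_i^{a'}\rangle-\delta^{aa'}\to0$ in $L^1(B_R)$ for every $R$.

\begin{lemma}\label{lem:split}
If the $u_i$ split, then $\nabla^2u_i\to0$ in $L^2(B_R)$ for every $R$, we have $X=\R^k\times Y$, and the $u_i$ subconverge to the projection. Conversely, if $X=\R^k\times Y$ with $x\in\{0\}\times Y$, then the projection is the limit of a splitting sequence.
\end{lemma}
\begin{proof}
If the $u_i$ split, their gradients are locally bounded by \eqref{eq:harmonic}. For each component, \eqref{eq:bochner2} and \eqref{eq:cutoff} give
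\[ \int\chi|\nabla^2u_i^a|^2\leq\int(|\nabla u_i^a|^2-1)\Delta\chi+C(R)\int_{B_{2R}}(b+b^2)\to0 . \]

Next, resolvent convergence implies that if $w_i\to w$ in $L^2$ with $\Delta w_i$ bounded in $L^2$, then $\Delta w_i\to\Delta w$ weakly. Suppose that some harmonic maps $u_i$ converge locally uniformly to $u$, and apply this to $\chi u_i^a$ and $\chi u_i^au_i^{a'}$. We find that $u$ is harmonic, and that
\begin{equation}\label{eq:gram}
\langle\nabla u_i^a,\nabla u_i^{a'}\rangle=\tfrac12\Delta(u_i^au_i^{a'})\to\langle\nabla u^a,\nabla u^{a'}\rangle\quad\text{weakly in }L^2_{loc}.
\end{equation}
For a splitting sequence the components of $u$ therefore have orthonormal gradients. On an $\mathrm{RCD}(0,n)$ space, harmonic functions with orthonormal gradients are the coordinates of a Euclidean factor (the functional splitting lemma of \cite{ABS}).

Conversely, let $\pi$ be a coordinate on the factor $\R^k$, so that $\pi$ is harmonic. Let $w=\chi\pi$, where $\chi$ is a limit of cutoff functions for $B_{2R}$. Resolvent convergence gives $w_i$ with $w_i\to w$ and $\Delta w_i\to\Delta w$ strongly in $L^2$. Let $u_i$ be the harmonic replacement of $w_i$ on $B_R$. By the Sobolev inequality,
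\[ \|u_i-w_i\|_{L^2(B_R)}\leq CR^2\|\Delta w_i\|_{L^2(B_R)}\to0. \]
By \eqref{eq:harmonic} the convergence $u_i\to\pi$ is locally uniform in $B_R$. Doing this for each coordinate, the functions in \eqref{eq:gram} converge weakly to $\delta^{aa'}$. Their gradients are locally bounded in $L^2$ by \eqref{eq:harmonic}, so \eqref{eq:PI} on small balls shows that they converge in $L^1_{loc}$. We finish by letting $R\to\infty$ slowly.
\end{proof}

\begin{lemma}\label{lem:volume}
If a blow-up limit is isometric to $\R^n$, then $m$ is the Lebesgue measure, and so the limiting entropy vanishes identically.
\end{lemma}
\begin{proof}
We have $m=c\,dx$ with $c>0$. The limiting entropy is $\log c$, so $c\leq1$ by \eqref{eq:mono}. Let $u_i$ be a splitting sequence converging to the identity. Then $|\det du_i|\to1$ in $L^1_{loc}$ and $\nabla\det du_i\to0$ in $L^2_{loc}$. By \eqref{eq:PI} we may assume that $\det du_i\to1$ in $L^1_{loc}$, after reversing orientations if necessary. For $\phi\in C_c(\R^n)$, a large fixed $R$ and large $i$, we have
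\[ \int_{B_R}\phi(u_i)\det du_i=k_i\int_{\R^n}\phi, \]
where the integer $k_i$ is the degree of $u_i$ over a ball containing the support of $\phi$. The left hand side tends to $c\int\phi$. So $c$ is an integer, and $c=1$.
\end{proof}

We will twice use the following point selection. Let $Z_i$ be closed sets containing points $x_i$ with $r_h(x_i)\to0$. Let $y_i$ minimize $r_h(y)/(1-d(y,x_i))$ on $Z_i\cap B(x_i,1)$, and put $s_i=r_h(y_i)$. Then $s_i\to0$, and
\begin{equation}\label{eq:pick}
r_h\geq s_i/2\quad\text{on }Z_i\cap B(y_i,R_is_i),\qquad R_i=\frac1{2r_h(x_i)}\to\infty .
\end{equation}

We now prove the last statement of Proposition~\ref{prop:limits}. The tangent cone at a regular point is clearly $\R^n$. Suppose that $\R^n$ is a tangent cone at a point of $\Sigma$. A diagonal argument gives a blow-up sequence converging to $\R^n$ with $r_h(x_i)\to0$. Choose $y_i,s_i$ as above, with $Z_i=M_i$. By Lemma~\ref{lem:volume} we have $\cN_{y_i}(1)\to0$, so \eqref{eq:mono} gives $\cN_{y_i}(ts_i^2)\to0$ for every $t$. By \eqref{eq:pick} the limit of $(M_i,s_i^{-2}g_i,y_i)$ is a complete smooth Ricci-flat manifold, and its entropy at the base point vanishes for all $t$. As $t\to\infty$ this entropy tends to the logarithm of the asymptotic volume ratio~\cite{Ni}. So the limit is $\R^n$ by the Bishop-Gromov theorem, and $\bar r=\infty$ on it. But $\bar r=1$ at the base point. This contradiction proves Proposition~\ref{prop:limits}.

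\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
The main step is to show that a blow-up limit of the form $\R^{n-2}\times Y$ has no singular points. We begin with a Liouville property.

\begin{lemma}\label{lem:liouville}
Along a blow-up sequence let $w_i$ be continuous functions on $B_{R_i}$, where $R_i\to\infty$, with $|w_i|\leq CR^{1/4}$ on $B_R$ for $1\leq R\leq R_i$. Suppose that $\Delta w_i=\dv V_i+\mu_i$, where the $\mu_i$ are signed measures, and that $\|V_i\|_{L^1(B_R)}+|\mu_i|(B_R)\to0$ for every $R$. Then $w_i-\fint_{B_1}w_i\to0$ in $L^1(B_\rho)$ for every $\rho$.
\end{lemma}
\begin{proof}
Fix $R>\rho\geq1$ and let $\chi$ be the cutoff function for $B_R$. For smooth $\phi$ with $|\phi|\leq1_{B_\rho}$ we have
\[ \int\phi\,(P_R(\chi w_i)-w_i)=\int_0^R\!\!\int w_i\Big(\Delta(\chi P_s\phi)-(\Delta\chi)P_s\phi-2\langle\nabla\chi,\nabla P_s\phi\rangle\Big)ds. \]
By the equation for $w_i$ and \eqref{eq:grad} with $q=\infty$, the contribution of the first term tends to zero, uniformly in $\phi$. By \eqref{eq:cutoff} and \eqref{eq:grad} with $q=1$, the other two contribute at most
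\[ C\rho^nR^{1/4}\int_0^R(R^{-2}+R^{-1}s^{-1/2})\,ds\leq C\rho^nR^{-1/4}. \]
Also $|\nabla P_R(\chi w_i)|\leq CR^{-1/4}$. So in $L^1(B_\rho)$ the distance from $w_i$ to the constants is at most $C(\rho)R^{-1/4}+o(1)$, and $R$ is arbitrary.
\end{proof}

Now let $X=\R^k\times Y$ with $k=n-2$ and $x\in\{0\}\times Y$. Let $u=u_i$ be a splitting sequence converging to the projection. As in \cite{CN}, consider the forms $\omega^\ell=du^1\wedge\dots\wedge du^\ell$ for $1\leq\ell\leq k$. For $\omega=\omega^\ell$ and $\epsilon>0$ put
\[ N=(|\omega|^2+\epsilon)^{1/2},\qquad\Theta(\xi,\zeta)=\langle\iota_\xi\omega,\iota_\zeta\omega\rangle/N. \]
Then $|\Theta|\leq C|\omega|$ and $|\nabla\Theta|\leq C|\nabla\omega|$. The rough Laplacian of $du^a$ is $\Ric(\nabla u^a,\cdot)$, so on $B_8$ we have
\[ \Delta N\geq\langle\Delta\omega,\omega\rangle/N\geq\langle\Ric,\Theta\rangle-C|\nabla^2u|^2\geq\dv\langle S,\Theta\rangle-C(|\nabla^2u|^2+b^2). \]
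Letting $\epsilon\to0$, we find that
\begin{equation}\label{eq:omega}
\Delta|\omega^\ell|=\dv V^\ell+\mu^\ell,\qquad|V^\ell|\leq Cb|\omega^\ell|,
\end{equation}
where $\mu^\ell$ is a signed measure bounded below by $-C(|\nabla^2u|^2+b^2)$. By Lemma~\ref{lem:split} the mass of its negative part tends to zero. For the cutoff function $\chi$ of $B_4$ we also have
\[ \int\chi\,d\mu^\ell=\int(|\omega^\ell|-1)\Delta\chi+\int\langle V^\ell,\nabla\chi\rangle\to0 . \]
Hence $|\mu^\ell|(B_4)\to0$. Choose $\delta_i\to0$ so slowly that $|\mu^\ell|(B_4)/\delta_i\to0$ for all $\ell$. For $y\in B_3$ and $r\leq1$ we call $B(y,r)$ \emph{good} if
\begin{equation}\label{eq:good}
r^2|\mu^\ell|(B(y,r))\leq\delta_i\int_{B(y,r)}|\omega^\ell|\qquad\text{for all }\ell\leq k,
\end{equation}
and \emph{bad} otherwise. The radii of bad balls tend to zero uniformly as $i\to\infty$.

Below, a triangular matrix means a lower triangular matrix with positive diagonal. If $u$ is replaced by $Au$ with $A$ triangular, then $\omega^\ell$, $V^\ell$ and $\mu^\ell$ are all multiplied by the same positive constant. So \eqref{eq:omega} and \eqref{eq:good} are unchanged. They are also invariant under rescaling.

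\begin{lemma}\label{lem:transform}
Let $y_i\in B_3$ and $s_i\to0$, and suppose that $B(y_i,r)$ is good for all $r\in[s_i,1]$. Then there are triangular matrices $A_i$ such that the maps $s_i^{-1}A_i(u_i-u_i(y_i))$ split along $(M_i,s_i^{-2}g_i,y_i)$.
\end{lemma}
\begin{proof}
Write $G(u)$ for the matrix $\langle\nabla u^a,\nabla u^{a'}\rangle$. For large $i$ its average over any ball in $B_4$ is positive definite, by unique continuation. So there is a unique triangular $A(r)$ with $\fint_{B(y_i,r)}G(A(r)u)=\mathrm{Id}$. Put
\[ e_i(r)=\fint_{B(y_i,r)}|G(A(r)u)-\mathrm{Id}|. \]
This is continuous in $r$, and it tends to zero uniformly on compact subsets of $(0,1]$.

We claim that the following holds for a small fixed $\epsilon$. If $\rho_i\to0$, $\rho_i\geq s_i$ and $e_i\leq\epsilon$ on $[\rho_i,1]$, then the maps $f=\rho_i^{-1}A(\rho_i)(u-u(y_i))$ split along $(M_i,\rho_i^{-2}g_i,y_i)$.

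For $\rho_i\leq r\leq r'\leq\min(2r,1)$, the average of $G(A(r')u)$ over $B(y_i,r)$ is within $C\epsilon$ of the identity. So $|A(r)A(r')^{-1}-\mathrm{Id}|\leq C\epsilon$. Iterating this and using \eqref{eq:harmonic}, in the rescaled metric we get
\[ |\nabla f|\leq CR^{C\epsilon}\quad\text{on }B(y_i,R),\qquad1\leq R\leq1/(2\rho_i). \]
We fix $\epsilon$ so that the exponent is at most $1/(4n)$. By \eqref{eq:harmonic} the Hessians of the $f^a$ are bounded in $L^2_{loc}$.

Suppose inductively that $(f^1,\dots,f^{\ell-1})$ splits, so that the Hessians of these functions tend to zero in $L^2_{loc}$. For $a<\ell$ we have
\[ \Delta\langle\nabla f^a,\nabla f^\ell\rangle=2\langle\nabla^2f^a,\nabla^2f^\ell\rangle+2\Ric(\nabla f^a,\nabla f^\ell). \]
On each fixed ball, the last term is the divergence of a vector field of size $O(b)$ plus a function of size $O(b|\nabla^2f|+b^2)$. So Lemma~\ref{lem:liouville} applies. Since the average over the unit ball vanishes, we get $\langle\nabla f^a,\nabla f^\ell\rangle\to0$ in $L^1_{loc}$. Consequently $|\omega^\ell(f)|^2-|\nabla f^\ell|^2\to0$ in $L^1_{loc}$. By \eqref{eq:omega} and \eqref{eq:good}, Lemma~\ref{lem:liouville} also applies to $|\omega^\ell(f)|$. So $|\nabla f^\ell|^2$ is asymptotically constant, and the constant is its average over the unit ball, which is $1$. This completes the induction and proves the claim.

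In particular $e_i(\rho_i)\to0$ in the situation of the claim. If $e_i$ exceeded $\epsilon$ somewhere in $[s_i,1]$ along a subsequence, then the largest $\rho_i$ with $e_i(\rho_i)=\epsilon$ would contradict this. So the claim applies with $\rho_i=s_i$.
\end{proof}

\begin{lemma}\label{lem:slice}
There are $z_i\to0$ in $\R^k$ such that no bad ball has its center in $u_i^{-1}(z_i)$.
\end{lemma}
\begin{proof}
For each $y\in B_3$ which is the center of a bad ball, choose a bad ball $B(y,r)$ whose radius is more than half the supremum of the bad radii at $y$. Lemma~\ref{lem:transform} applies to any sequence of such points, with $s_i=2r$. So for all large $i$, independently of $y$, there is a triangular $A$ with
\[ |\nabla(Au)|\leq C\ \text{ on }B(y,5r),\qquad\fint_{B(y,r)}|\omega^\ell(Au)|\geq\tfrac12\ \text{ for all }\ell . \]
Let $\ell$ be an index for which \eqref{eq:good} fails, and let $a$ be the determinant of the upper left $\ell\times\ell$ block of $A$. On $B(y,5r)$ the first $\ell$ components of $u$ take values in an ellipsoid of volume $Cr^\ell/a$. The other components take values in a ball of radius $Cr$. Since $\omega^\ell(Au)=a\,\omega^\ell$ and $k=n-2$, the Lebesgue measure of the image satisfies
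\[ |u(B(y,5r))|\leq\frac{Cr^k}a\leq Cr^{-2}\int_{B(y,r)}|\omega^\ell|\leq\frac C{\delta_i}|\mu^\ell|(B(y,r)). \]
By the Vitali lemma, the image of the set of all such centers has measure at most $C\delta_i^{-1}\sum_\ell|\mu^\ell|(B_4)$. This tends to zero.
\end{proof}

We can now show that $X=\R^{n-2}\times Y$ has no singular points. By Proposition~\ref{prop:limits} the set $\Sigma$ is invariant under translations of $\R^{n-2}$. It has dimension at most $n-1$, so the regular points are dense in $\{0\}\times Y$. Near a regular point the $u_i$ converge in $C^1$ to a submersion. So every regular point of $\{0\}\times Y$, and hence every point of $\{0\}\times Y$, is a limit of points of $Z_i=u_i^{-1}(z_i)$.

Suppose that $\Sigma\neq\emptyset$. We may assume that the base point was chosen in $\Sigma$. It is then a limit of points of $Z_i$ at which $r_h\to0$. Starting from these points, choose $y_i\in Z_i$ and $s_i$ as in \eqref{eq:pick}. By Lemmas~\ref{lem:slice}, \ref{lem:transform} and~\ref{lem:split}, the limit of $(M_i,s_i^{-2}g_i,y_i)$ is a product $X'=\R^{n-2}\times Y'$. Its projection is a limit of harmonic maps whose zero sets are the $Z_i$. As before, every point of $\{0\}\times Y'$ is a limit of points of $Z_i$, so \eqref{eq:pick} gives $\bar r\geq\frac12$ there. By translation invariance $X'$ has no singular points. Thus $Y'$ is a complete flat surface with quadratic area growth, and $X'=\R^n$. Then $\bar r=\infty$ on $X'$, whereas $\bar r=1$ at the base point. This is a contradiction.

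Next let $X=\R^{n-3}\times C(Z)$ be a blow-up limit which is a metric cone. Away from the axis its tangent cones split off $\R^{n-2}$, so they are smooth, and hence Euclidean. By Proposition~\ref{prop:limits} the complement of the axis is regular. So $Z$ is a closed surface of constant curvature $1$. It is orientable, because compact subsets of the regular part embed in the $M_i$. Its area is at most $4\pi$ by the Bishop inequality, so $Z$ is the round sphere and $X=\R^n$. Together with the stratification of \cite{DPG}, this shows that
\begin{equation}\label{eq:dim}
\dim_{\mathcal H}\Sigma\leq n-4\qquad\text{for every blow-up limit.}
\end{equation}

We make \eqref{eq:dim} quantitative by compactness. Let $s=n-4+\eta$. We claim that there is $\theta\in(0,\sqrt T)$ with the following property. If $(M,g)\in\cM$ and $\rho\leq\theta$, then $\{r_h\leq\theta\rho\}\cap B(x,\rho)$ is covered by balls with radii
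\[ \rho_j\geq\theta\rho,\qquad\sum\rho_j^s\leq\tfrac12\rho^s. \]
Otherwise, counterexamples with $\theta_i\to0$, rescaled so that $\rho=1$, form a blow-up sequence. By \eqref{eq:dim} the compact set $\Sigma\cap\overline B(x,1)$ in the limit is covered by finitely many open balls with $\sum\rho_j^s\leq\frac12$. For large $i$ the corresponding balls in $M_i$ cover $\{r_h\leq\theta_i\}\cap B_1$, which is a contradiction.

Given $r\leq\theta^2$, cover $B(x,1)$ by a bounded number of balls of radius $\theta$. Repeatedly apply the claim to every ball of radius at least $r/\theta$. This process stops, and it covers $\{r_h\leq r\}\cap B(x,1)$ by balls with $r\leq\rho_j<r/\theta$ and $\sum\rho_j^s\leq C$. There are at most $Cr^{-s}$ of them, so \eqref{eq:main} follows from \eqref{eq:gauss}. For $r>\theta^2$ the estimate is trivial.

If $M$ is not orientable, its orientation cover satisfies our hypotheses with $2K$ in place of $K$. Let $\iota$ be the deck involution. To transfer the covering estimate to $M$, it is enough to show that $d(y,\iota y)\geq c\,r_h(y)$ on the cover, since this bounds the harmonic radius at the image of $y$ from below by a multiple of $r_h(y)$. If this failed, then after rescaling we would have $d(y_i,\iota_iy_i)=1$ and $r_h(y_i)\to\infty$. In harmonic coordinates the metrics would converge in $C^\alpha$ to a constant metric. The $\iota_i$, having harmonic components, would converge in $C^1$ to an affine involution $L$. Choose the origin so that $L$ is linear. The maps $\psi_i=\frac12(\mathrm{id}+L\circ\iota_i)$ converge to the identity in $C^1$, and $\psi_i\circ\iota_i=L\circ\psi_i$. So the unique zero of $\psi_i$ near the origin would be fixed by $\iota_i$, which is impossible.

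Finally, for a convergent sequence in $\cM$ the covering estimate passes to the limit. So $\Sigma$ has local Minkowski dimension at most $n-4$. The remaining statements of Theorem~\ref{thm:main} follow from the discussion around \eqref{eq:harm}. In the last case the limit is a $W^{1,p}$ solution of the Einstein equation in harmonic coordinates, and so it is smooth.

\section{Proof of Theorem \ref{thm:four}}\label{sec:four}
We use the bubble decomposition of Anderson-Cheeger~\cite{AC91} and Cheeger-Naber~\cite{CN}, with the Nash entropy in place of the volume ratio. It is enough to show that any sequence $M_i$ as in the theorem has a subsequence of mutually diffeomorphic manifolds. The diameters are bounded, so we may assume that the $M_i$ have a compact limit.

By Section~\ref{sec:main}, a four-dimensional blow-up limit which is a metric cone is smooth and Ricci-flat away from its vertex. So it is $\R^4/\Gamma$, where $\Gamma$ acts freely on $S^3$ and $|\Gamma|\leq N_0(v)$. Its measure is the Riemannian one, so its entropy at the vertex is $-\log|\Gamma|$. Fix $0<\delta<\log(1+1/N_0)$. Suppose that a blow-up limit $(X,x)$ satisfies
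\begin{equation}\label{eq:pinch}
-\log N\leq\cN_x(t)\leq-\log N+\delta\qquad\text{for all }t,
\end{equation}
where $N\leq N_0$ is an integer. Then its tangent cones at $x$ and at infinity all have $|\Gamma|=N$. So its volume ratio at $x$ is constant, and $X$ is itself such a cone.

Let $X$ be the limit of the $M_i$, or of a blow-up sequence formed from them. In both cases the entropies converge along a subsequence, by \eqref{eq:grad} and \eqref{eq:gauss}. By \eqref{eq:mono}, $\cN_x(t)$ has a limit as $t\to0$ at each $x\in X$. So every tangent cone at $x$ has constant entropy at its base point. Passing to a further tangent cone, we see that the constant is $-\log N$ for an integer $N$, which we call the order of $x$. By \eqref{eq:pinch} each tangent cone at $x$ has the form $\R^4/\Gamma$ with $|\Gamma|=N$. By Proposition~\ref{prop:limits}, the points of $\Sigma$ are exactly those of order at least two. The set $\Sigma$ is finite, because the tangent cones, including those at infinity, are regular away from their vertices.

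Let $x\in\Sigma$ have order $N$. Let $U_i\subset M_i$ be closed balls converging to a small ball about $x$ which contains no other singular point. Let $s_i>0$ be the smallest number such that
\[ \cN_{y_i}(s_i^2)\leq-\log N+\delta\qquad\text{for some }y_i\in U_i. \]
Then $s_i\to0$, and $y_i\to x$ by \eqref{eq:mono}. Let $X'$ be the limit of $(M_i,s_i^{-2}g_i,y_i)$. All of its points satisfy $\cN(1)\geq-\log N+\delta$, so its singular points have order less than $N$.

By \eqref{eq:mono}, every limit centered at $y_i$ at scales $\rho_i$ with $s_i\ll\rho_i\ll1$ satisfies \eqref{eq:pinch}. So for any $\epsilon>0$ there are $R,\sigma>0$ with the following property. For large $i$ and all $\rho\in[Rs_i,\sigma]$, the annulus $B(y_i,4\rho)\setminus B(y_i,\rho/4)$ is, after rescaling, $\epsilon$-close in $C^\alpha$ to an annulus in some $\R^4/\Gamma$. For successive dyadic values of $\rho$ the transition maps are $C^1$-close to isometries. We compose the charts with these isometries and interpolate on the overlaps, as in \cite{AC91,CN}. This identifies the whole neck with an annulus in a single cone $\R^4/\Gamma$, by a map which is close to an isometry at every scale. Along a subsequence $\Gamma$ is fixed, and the identifications at the two ends of the neck converge in $C^1$ to charts on regular annuli in $X$ and in $X'$.

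We repeat this at the singular points of $X'$, and so on. The order decreases at each step, so the process stops. It writes each $M_i$ as a union of necks $(S^3/\Gamma)\times[0,1]$ and of finitely many fixed compact domains in the regular parts of the limits. The attaching maps converge in $C^1$, so they are isotopic for large $i$. Hence the $M_i$ are eventually diffeomorphic.

\end{document}
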